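\documentclass[11pt,a4paper]{amsart}
\usepackage{fullpage}
\usepackage{amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{rem}[thm]{Remark}
\newtheorem{conj}[thm]{Conjecture}
\numberwithin{equation}{section}

\def\leq{\leqslant}
\def\geq{\geqslant}
\def\F{\mathbb{F}}
\def\Z{\mathbb{Z}}
\def\PP{\mathbb{P}}
\def\tPP{\widetilde{\mathbb{P}}}
\def\dlQ{\mathrm{Q}}
\def\Einfty{$\mathcal{E}_\infty$ }

\title{Free \Einfty ring spectra and the order of nilpotence in the stable stems}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
By Nishida's theorem, every element of positive degree in the stable homotopy of spheres is nilpotent. For elements of prime order his bound on the order of nilpotence is linear in the stem, but in general it is exponential.

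We show that an element $x$ of order $k$ in the $n$-stem satisfies $x^{(2n+4)k}=0$. So the bound is linear for elements of any fixed order, and at each prime it is subexponential for all elements. The proof replaces James periodicity by a property of the homology of free \Einfty ring spectra. It also applies to torsion in the image of the transfer in any \Einfty ring spectrum, and there the dependence on $k$ is optimal up to a logarithmic factor.
\end{abstract}

\maketitle

\section*{Introduction}

If $x\in\pi_n(S)$ and $n>0$, then Nishida's theorem~\cite{Nishida} says that $x^N=0$ for some~$N$. How large $N$ has to be is an open problem. When $x$ has prime order, Nishida obtained a bound linear in~$n$. His proof of the general case uses James periodicity for stunted lens spaces, so its bound is exponential in~$n$. The nilpotence theorem of Devinatz, Hopkins \& Smith~\cite{DHS} gives no rate of growth, and we know of no subexponential bound in the literature. Much more is expected: Burklund~\cite[section~2]{Burklund} observes that the Hopkins--Smith conjecture on the Adams--Novikov vanishing curve would give $N=n^{1+o(1)}$.

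We show that if $p$ is a prime and $p^rx=0$, then we may take
\[
N = p^r+(2n+3)\,\frac{p^r-1}{p-1}.
\]
This proves the predicted bound unconditionally for all elements of order $n^{o(1)}$. Together with Burklund's estimate of the exponent of the stable stems, it gives $N=p^{o(n)}$ for all $p$-primary elements. We do \emph{not} prove the predicted bound for elements of arbitrary order, and an example related to $K$-theory shows that this would need more than the ingredients used here.

Our use of free algebras resembles that of Baker~\cite{Baker}, who applies the free \Einfty functor to small iterated mapping cones and reads off the structure of the resulting spectra from the Dyer--Lashof monomials which generate their homology. He identifies the bottom cell with the unit. We suspend it to dimension~$n$ and invert it instead. The same generators then show that identities which hold after inverting the bottom cell already hold after multiplying by a power of it which is linear in the dimensions involved. For a single cell the homological fact used is Nakaoka's stability theorem~\cite{Nakaoka}; this way of viewing stability is developed by Galatius, Kupers \& Randal-Williams~\cite{GKRW}.

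The idea of lowering the order of an element by a power operation and the Kahn--Priddy theorem is Nishida's; see May's account in~\cite[chapter~II]{BMMS}. A related induction was used by Mathew, Naumann \& Noel~\cite{MNN} in their proof of May's nilpotence conjecture. The new ingredient is Proposition~\ref{prop:Inverse}, which untwists a power operation at an additive cost independent of the power of $x$ to which it is applied.

\tableofcontents

\noindent
\textbf{Conventions:}
We fix a prime $p$ and, except in Corollary~\ref{cor:Integral}, work $p$-locally. We write $H_*(-)$ for mod~$p$ homology and identify \Einfty ring spectra with commutative $S$-algebras~\cite{EKMM}. The free commutative $S$-algebra on $Y$ is $\PP Y=\bigvee_{w\geq0}D_wY$, where $D_w$ is the $w$-th extended power. For a spectrum $X$ under $S^0$, the reduced free algebra $\tPP X$ is the universal \Einfty ring spectrum receiving a map from $X$ which extends the unit.

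\noindent
\textbf{Notation:}
Let $B=BC_p$, with one cell in each dimension, and let $B^{[d]}$ be its $d$-skeleton. We write $\rho$ for the bundle associated with the real regular representation of $C_p$, and $B_d^\xi$ for the Thom spectrum of a virtual bundle $\xi$ over $B^{[d]}$. Thus $B_d^0=\Sigma^\infty_+B^{[d]}$. The transfer $\Sigma^\infty_+B\to S$ and its restrictions to skeleta are denoted by~$\tau$.

\section{Free \Einfty ring spectra on mapping cones}\label{sec:Free}

Let $X$ be a finite CW spectrum with one $0$-cell, all other cells in positive dimensions, and $H_0(X)=\F_p$. The examples we need are
\[
S^0,\qquad S^0\cup_pe^1,\qquad S^0\cup_\eta e^2\cup_2e^3,
\]
the last of these for $p=2$. Let $n\geq0$, with $n$ even if $p$ is odd, and set
\[
U=\PP(\Sigma^nX),\qquad U_w=\Sigma^{-nw}D_w(\Sigma^nX).
\]
We call $\Sigma^{nw}U_w$ the summand of \emph{weight}~$w$ in~$U$. The bottom cell of $\Sigma^nX$ gives an element $\iota\in\pi_n(U)$ of weight~$1$. Multiplication by $\iota$ defines maps $U_w\to U_{w+1}$, whose telescope we denote by $U_\infty$. The localisation $U[\iota^{-1}]$ is an \Einfty ring spectrum with a weight decomposition
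\begin{equation}\label{eq:Weights}
U[\iota^{-1}]\sim\bigvee_{w\in\Z}\Sigma^{nw}U_\infty.
\end{equation}
In weight $w\geq0$, the localisation map is the suspension of $U_w\to U_\infty$.

We recall the homology of $U$ from~\cite{CLM} and~\cite[chapter~IX]{BMMS}. Choose a homogeneous basis of $H_*(\Sigma^nX)$, writing $\iota$ also for its bottom element. Then $H_*(U)$ is a free graded commutative algebra. Its generators are the basis elements $y$, together with those admissible Dyer--Lashof monomials $\dlQ^Iy$ which satisfy the usual excess condition. If $I$ has length $k$ then $\dlQ^Iy$ has weight~$p^k$.

\begin{lem}\label{lem:Range}
The cofibre of $U_w\to U_{w+1}$ has no homology in degrees less than $(w+1)/2$.
\end{lem}
\begin{proof}
For a class $u$ of weight $v$, call $|u|-nv$ its \emph{reduced degree}; this is its degree as an element of $H_*(U_v)$. We claim that every generator other than $\iota$ has reduced degree at least half its weight.

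A Dyer--Lashof operation, possibly followed by a Bockstein, multiplies weight by $p$. If its value on $u$ is non-zero, then this value has degree at least $p|u|$. So the ratio of reduced degree to weight does not decrease. For a basis element $y\neq\iota$ this ratio is at least~$1$, which deals with the generators $\dlQ^Iy$.

Now consider a generator $\dlQ^I\iota$ with $I$ non-empty. The first operation applied to $\iota$ cannot be the $p$-th power, since by the Cartan formula all further operations would give $p$-th powers or zero. The lowest remaining possibility is $\dlQ^{n+1}\iota$ when $p=2$, and $\beta\dlQ^{n/2+1}\iota$ when $p$ is odd. It has weight $p$ and reduced degree $2p-3\geq p/2$. This proves the claim.

As $\iota$ is a polynomial generator, multiplication by it is injective on homology. In weight $w+1$ the cokernel has a basis of monomials in the other generators, and these have reduced degree at least $(w+1)/2$.
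\end{proof}

\begin{prop}\label{prop:Stable}
Let $F$ be a finite spectrum with cells of dimension at most $d$, where $d\geq0$. If $w\geq2d+2$, then
\[
[F,U_w]\longrightarrow[F,U_\infty]
\]
is a bijection.
\end{prop}
\begin{proof}
For $v\geq w$, the cofibre of $U_v\to U_{v+1}$ is connective and of finite type. By Lemma~\ref{lem:Range} it has no homology in degrees $\leq d+1$, so it is $(d+1)$-connected. Hence so is the cofibre $C$ of $U_w\to U_\infty$, and $[F,C]=0=[\Sigma F,C]$.
\end{proof}

\section{Some power operations}\label{sec:Power}

Let $R$ be an \Einfty ring spectrum. The diagonal of $B^{[d]}$ gives associative products
\[
R^*(B_d^\xi)\otimes R^*(B_d^{\xi'})\longrightarrow R^*(B_d^{\xi+\xi'}).
\]
Suppose that $\theta\in R^*(B_d^{\xi'})$ restricts on a fibre to a unit of $\pi_*(R)$. Then multiplication by $\theta$ is an isomorphism for every $\xi$, by induction over the cells of $B^{[d]}$. This is the Thom isomorphism.

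An element $y\in\pi_m(R)$ has a power operation $P(y)\in R^0(B_d^{m\rho})$, represented by
\[
B_d^{m\rho}\longrightarrow\bigl((S^m)^{\wedge p}\bigr)_{hC_p}
\longrightarrow(R^{\wedge p})_{hC_p}\longrightarrow R.
\]
It is natural for morphisms of \Einfty ring spectra, it restricts to $y^p$ on a fibre, and $P(0)=0$. For an integer $k\geq0$ we have
\begin{equation}\label{eq:Pk}
P(ky)=P(y)P(k),\qquad P(k)=k+\frac{k^p-k}{p}\,\tau\in R^0(B_d^0).
\end{equation}
The first formula is the multiplicativity of $P$. The second holds because $P(k)$ is the class of the $C_p$-set $\{1,\ldots,k\}^p$, which has $k$ fixed points and $(k^p-k)/p$ free orbits. See~\cite[chapters~I, II \& VIII]{BMMS} for these standard facts.

The class $P(y)$ lives on a Thom spectrum rather than on $B^{[d]}$ itself. Nishida removes this twist by making $m$ divisible by the James period of $B^{[d]}$. The next result removes it for every power of an element $x$, at the cost of a factor $x^{2d+2}$.

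\begin{prop}\label{prop:Inverse}
Let $x\in\pi_n(R)$, where $n\geq0$ and $n$ is even if $p$ is odd. For all $a\geq1$ and $d\geq0$ there is an element $W\in R^*(B_d^{-an\rho})$ for which
\[
W\,P(x^a)=x^{ap+2d+2}\in R^*(B_d^0).
\]
\end{prop}
\begin{proof}
Put $c=2d+2$ and take $X=S^0$ in Section~\ref{sec:Free}. There is an \Einfty morphism $U\to R$ sending $\iota$ to $x$, so by naturality it suffices to treat $R=U$ and $x=\iota$.

The class $P(\iota^a)$ has weight $ap$, since it factors through
\[
D_pD_a(S^n)\longrightarrow D_{ap}(S^n).
\]
It restricts to $\iota^{ap}$ on a fibre, so over $U[\iota^{-1}]$ it is a Thom class. Hence there is a unique $W'\in U[\iota^{-1}]^*(B_d^{-an\rho})$ with
\[
W'P(\iota^a)=\iota^{ap+c}.
\]
These Thom spectra are finite, so their $U[\iota^{-1}]$-cohomology is the direct sum of its weight components. By uniqueness, $W'$ has weight~$c$. Using~\eqref{eq:Weights}, it is therefore a map
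\[
\Sigma^{anp}B_d^{-an\rho}\longrightarrow U_\infty.
\]
The bundle $an\rho$ has rank $anp$, so the domain has cells in dimensions $0,\ldots,d$. By Proposition~\ref{prop:Stable}, $W'$ lifts to a map into $U_c$. This lift is a class $W\in U^*(B_d^{-an\rho})$ of weight~$c$.

Now $WP(\iota^a)$ and $\iota^{ap+c}$ are two maps $B_d^0\to U_{ap+c}$ which agree in $U_\infty$. Since $ap+c\geq2d+2$, they are equal by Proposition~\ref{prop:Stable}.
\end{proof}

\begin{cor}\label{cor:Lower}
With $x$ as above, suppose that $p^sx^a=0$, where $a,s\geq1$. Then for every $d\geq0$,
\[
p^{s-1}x^{ap+2d+2}\,\tau=0\in R^*(B_d^0).
\]
\end{cor}
\begin{proof}
By~\eqref{eq:Pk} and Proposition~\ref{prop:Inverse},
\[
0=W\,P(p^sx^a)=W\,P(x^a)P(p^s)
=x^{ap+2d+2}\Bigl(p^s+p^{s-1}\bigl(p^{s(p-1)}-1\bigr)\tau\Bigr).
\]
The first term on the right vanishes since $p^sx^a=0$, and $p^{s(p-1)}-1$ is a $p$-local unit.
\end{proof}

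\section{The order of nilpotence}\label{sec:Nilpotence}

For an \Einfty ring spectrum $R$, let $T_d(R)\lhd\pi_*(R)$ be the image of the $\pi_*(R)$-module homomorphism
\[
\tau_*\colon R_*(B_d^0)\longrightarrow\pi_*(R).
\]

\begin{thm}\label{thm:General}
Let $x\in\pi_n(R)$ with $n\geq0$. Suppose that $x\in T_d(R)$ and $p^rx=0$. For $i\geq0$ set
\[
a_i=p^i+(2d+3)\,\frac{p^i-1}{p-1}.
\]
Then $p^{r-i}x^{a_i}=0$ for $0\leq i\leq r$. In particular, $x^{a_r}=0$.
\end{thm}
\begin{proof}
If $p$ and $n$ are both odd then $x^2=0$ and there is nothing to prove, so we exclude this case. Choose $z\in R_n(B_d^0)$ with $\tau_*z=x$. We use induction on $i$, noting that
\[
a_0=1,\qquad a_{i+1}=pa_i+2d+3.
\]
The case $i=0$ is the hypothesis. Suppose that $i<r$ and $p^{r-i}x^{a_i}=0$. By Corollary~\ref{cor:Lower},
\[
p^{r-i-1}x^{pa_i+2d+2}\,\tau=0\in R^*(B_d^0).
\]
Evaluating this cohomology class on $z$ gives $p^{r-i-1}x^{pa_i+2d+3}=0$, as required.
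\end{proof}

The Kahn--Priddy theorem~\cite{KP} states that for $n>0$ the transfer maps the $n$-th stable homotopy group of $B$ onto the $p$-primary group $\pi_n(S)$. By cellular approximation,
\begin{equation}\label{eq:KP}
\pi_n(S)\subseteq T_n(S)\qquad(n>0).
\end{equation}
Taking $R=S$ and $d=n$ in Theorem~\ref{thm:General} gives our main result.

\begin{thm}\label{thm:Sphere}
If $x\in\pi_n(S)$ with $n>0$ and $p^rx=0$, then $x^N=0$ for
\[
N=p^r+(2n+3)\,\frac{p^r-1}{p-1}\leq(2n+4)p^r.
\]
\end{thm}

\begin{cor}\label{cor:Integral}
An element $x$ of order $k$ in the $n$-th stable stem of the integral sphere, $n>0$, satisfies $x^{(2n+4)k}=0$.
\end{cor}
\begin{proof}
Each primary component of $x$ has order at most $k$, and components at different primes multiply to zero.
\end{proof}

\begin{rem}
If $\alpha\in\pi_d(S)$ with $d>0$, then by~\eqref{eq:KP} the ideal generated by $\alpha$ in $\pi_*(R)$ lies in $T_d(R)$. So an element of this ideal which has non-negative degree and is killed by $p^r$ has vanishing $(2d+4)p^r$-th power. This bound does not depend on $R$ or on the degree of the element.
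\end{rem}

So far we have not used the nilpotence theorem. It enters through the following estimates. Let $g(n)$ be the largest filtration in which the $\mathrm{E}_\infty$-term of the $p$-local Adams--Novikov spectral sequence for $S$ is non-zero in a stem $\leq n$. Hopkins and Smith deduced from~\cite{DHS} that $g(n)=o(n)$. Burklund~\cite[section~2]{Burklund} proves that for $n>0$, $\pi_n(S)$ is killed by $p^r$ for some $r$ satisfying
\begin{equation}\label{eq:Exponent}
r\leq
\begin{cases}
\tfrac54\,g(n)+\log_2n+2&\text{if $p=2$},\\[3pt]
\tfrac{p}{2(p-1)^2}\,g(n)+\log_pn+1&\text{if $p$ is odd}.
\end{cases}
\end{equation}
He also proves that $\pi_n(S)$ has $p$-rank at most $\exp(O(\log^3n))$, see~\cite[section~1.2]{Burklund}.

\begin{thm}\label{thm:Subexp}
Every $x\in\pi_n(S)$ with $n>0$ satisfies $x^N=0$ whenever
\[
N\geq4pn(n+2)\,p^{5g(n)/4},
\]
and the right hand side is $p^{o(n)}$. More generally, there is a function $L(n)=p^{o(n)}$ such that every product of $L(n)$ elements of $\pi_*(S)$ with degrees between $1$ and $n$ is zero.
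\end{thm}
\begin{proof}
The first statement follows by substituting~\eqref{eq:Exponent} into Theorem~\ref{thm:Sphere}. Let $N(n)$ be the least integer satisfying the displayed inequality; it is non-decreasing in~$n$.

The group $\bigoplus_{1\leq k\leq n}\pi_k(S)$ has $M(n)\leq\exp(O(\log^3n))$ homogeneous generators. A product of $L(n)=M(n)N(n)$ elements of this group is a linear combination of monomials of length $L(n)$ in the generators. In each monomial some generator occurs at least $N(n)$ times, so by graded commutativity the monomial is zero.
\end{proof}

\section{Some other examples}\label{sec:Examples}

\subsection{An example related to $H\Z$}
For suitable complexes $X$, Proposition~\ref{prop:Stable} gives linear bounds which do not involve the order of~$x$.

\begin{prop}\label{prop:Extend}
Let $X$ and $n$ be as in Section~\ref{sec:Free}, and suppose that $x\in\pi_n(S)$ extends to a map $\Sigma^nX\to S$. If $\alpha\in\pi_d(S)$ maps to zero in $\pi_d(\tPP X)$, then $x^{2d+2}\alpha=0$.
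\end{prop}
\begin{proof}
Multiplying the inclusion $\Sigma^nX\to U$ by $\iota^{-1}$ gives a map $X\to U[\iota^{-1}]$ extending the unit, hence an \Einfty morphism $\tPP X\to U[\iota^{-1}]$. So $\alpha$ maps to zero in $U[\iota^{-1}]$. Therefore $\iota^{2d+2}\alpha\in\pi_d(U_{2d+2})$ maps to zero in $\pi_d(U_\infty)$, and it is zero by Proposition~\ref{prop:Stable}. Now apply the \Einfty morphism $U\to S$ determined by the extension of~$x$.
\end{proof}

When $X=S^0\cup_pe^1$, Steinberger's theorem~\cite[theorem~III.4.1]{BMMS} says that $\tPP X$ is a wedge of suspensions of $H\F_p$, and we recover Nishida's linear bound for elements of order~$p$. The first of Baker's spectra gives a different criterion.

\begin{cor}\label{cor:Mj1}
Let $p=2$ and $x\in\pi_n(S)$ with $n>0$. If $\eta x=0$ and $0\in\langle x,\eta,2\rangle$, then $x^{2n+3}=0$, whatever the order of~$x$.
\end{cor}
\begin{proof}
The hypotheses say that $x$ extends over $\Sigma^nX$ for $X=S^0\cup_\eta e^2\cup_2e^3$. Here $\tPP X$ is the Thom spectrum $Mj_1$ of~\cite[section~2]{Baker}. It is a wedge of Eilenberg--Mac~Lane spectra by~\cite[theorem~III.4.2]{BMMS}; see~\cite[section~6]{Baker}. So its unit factors through $H\Z$ and kills~$x$. Take $\alpha=x$ in Proposition~\ref{prop:Extend}.
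\end{proof}

\subsection{An example related to $K$-theory}
We show that the factor $p^r$ in Theorem~\ref{thm:General} cannot be avoided. Let $K$ denote $p$-complete periodic complex $K$-theory, and fix $r\geq1$.

\begin{lem}\label{lem:KTransfer}
If $R$ is a commutative $K$-algebra, then every element of $\pi_*(R)$ killed by $p^r$ lies in $T_d(R)$ for $d=2(p-1)r$.
\end{lem}
\begin{proof}
Put $j=(p-1)r$. By~\cite{Kambe},
\[
K^0(B^{[2j]})=\Z_p[L]/\bigl(L^p-1,(L-1)^{j+1}\bigr),\qquad K^1(B^{[2j]})=0,
\]
and $\tau=1+L+\cdots+L^{p-1}$. Let $\zeta$ be a primitive $p$-th root of unity and $\varpi=\zeta-1\in\Z_p[\zeta]$. Sending $L$ to $\zeta$ identifies the reduced group with $(\varpi)/(\varpi^{j+1})$, which is a free $\Z/p^r$-module of rank $p-1$. The reduced part $\tau-p$ of the transfer corresponds to $-p$, a unit multiple of $\varpi^{p-1}$. So it is part of a basis.

It follows that $\tau-p$ factors through a split monomorphism of $K$-modules
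\[
K/p^r\longrightarrow F(\Sigma^\infty B^{[2j]},K).
\]
Dually, the transfer $K\wedge\Sigma^\infty B^{[2j]}\to K$ is a split epimorphism onto $\Sigma^{-1}K/p^r$ followed by the boundary map to~$K$. After smashing with $R$ over $K$, the image of this boundary map in homotopy is the kernel of~$p^r$.
\end{proof}

\begin{prop}\label{prop:Sharp}
If $R$ is a commutative $K$-algebra and $x\in\pi_0(R)$ satisfies $p^rx=0$, then $x^{(4r+4)p^r}=0$. There is such a pair $R,x$ for which $x^{p^r-1}\neq0$.
\end{prop}
\begin{proof}
The first statement follows from Theorem~\ref{thm:General} and Lemma~\ref{lem:KTransfer}.

For the second we work with $K(1)$-local commutative $K$-algebras. Their $\pi_0$ has a natural operation $\theta$ for which $\psi(u)=u^p+p\theta(u)$ is a ring endomorphism. By McClure's theorem, the free such algebra $F$ on a class $y$ of degree~$0$ has
\[
\pi_*(F)=K_*[y,\theta y,\theta^2y,\ldots]^\wedge_p;
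\]
see~\cite[chapter~IX]{BMMS} and~\cite{Hopkins}. The classes $\theta^iy$ form a regular sequence. So $K$, regarded as an $F$-module via $y\mapsto0$, is the $K(1)$-localisation of the telescope of the quotients $F/(y,\ldots,\theta^jy)$.

Let $A$ be the $p$-completed monoid algebra over $K$ of the discrete monoid $\{1,t,t^2,\ldots\}$. Then $\pi_*(A)=K_*[t]^\wedge_p$ and $\psi(t)=t^p$. Map $F\to A$ by $y\mapsto p^rt$ and set
\[
R=L_{K(1)}(A\wedge_FK).
\]
The image $x\in\pi_0(R)$ of $t$ satisfies $p^rx=0$. As an $A$-module, $R$ is the localised telescope of the quotients $A/(b_0,\ldots,b_j)$, where
\[
b_i=\theta^i(p^rt)=k_it^{p^i},\qquad k_0=p^r,\qquad k_{i+1}=\frac{k_i-k_i^p}{p}.
\]
For $i\leq r$ the integer $k_i$ has $p$-adic valuation $r-i$. Hence every $b_i$ lies in the ideal $(p,t^{p^r})$.

The quotient $M=A/(p,t^{p^r})$ by this regular sequence is $K(1)$-local, and it has a unital product over $A$ by~\cite{Strickland}. Thus each $b_i$ acts on $M$ by a null map of $A$-modules. So $A\to M$ extends successively over the quotients $A/(b_0,\ldots,b_j)$, and hence over~$R$. The resulting map sends $x^{p^r-1}$ to
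\[
t^{p^r-1}\in\pi_0(M)=\F_p[t]/(t^{p^r}),
\]
which is non-zero.
\end{proof}

\section{Speculation and conjectures}\label{sec:Speculation}

By Theorem~\ref{thm:Sphere}, any improvement of~\eqref{eq:Exponent} improves the bound in Theorem~\ref{thm:Subexp}. For example, the Hopkins--Smith conjecture $g(n)=n^{1/2+o(1)}$ predicts a nearly linear bound, but a polynomial one would already follow if the exponent of the group $\pi_n(S)$ were polynomial in~$n$. This is the case for the image of~$J$. We therefore single out the following weak form of the prediction recorded by Burklund.

\begin{conj}
For each prime $p$ there is a constant $C$ such that $x^{Cn^C}=0$ for all $n>0$ and all $x\in\pi_n(S)$.
\end{conj}

We have not been able to prove this. Proposition~\ref{prop:Sharp} shows that an argument which uses only the order of $x$ and the fact that $x$ is a transfer must lose a factor of about~$p^r$. To avoid this loss without bounding the order, one has to use more about~$x$, such as the vanishing of its image in complex bordism. Corollary~\ref{cor:Mj1} suggests a possible route. One could look for a complex $X$ over which a polynomial power of $x$ extends, and for which $\tPP X$ kills a polynomial power of~$x$. Proposition~\ref{prop:Extend} would then give the conjecture.

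\end{document}
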